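\documentclass[12pt,oneside]{amsart}

\usepackage{geometry}
\usepackage{mathrsfs}
\usepackage{amsthm,amssymb,amsmath}

\newtheorem{conjecture}{Conjecture}
\newtheorem{question}[conjecture]{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}{Claim}

\def\NN{\mathbb{N}}
\def\RR{\mathbb{R}}
\def\TT{\mathbb{T}}
\def\ZZ{\mathbb{Z}}
\def\Sn{\mathscr{S}}
\newcommand{\wh}{\widehat}

\title{The smallest sine sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mathscr{S}(N)$ be the infimum of the uniform norm of a sum of $N$ sines with distinct positive integer frequencies. The problem of estimating $\mathscr{S}(N)$ goes back to Bohr. Bourgain showed that $\mathscr{S}(N)\ll N^{2/3}$, while the known lower bounds exceed the trivial bound $N^{1/2}$ only by a logarithmic factor.

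We show that $1/2$ is not the true exponent, by proving that $\mathscr{S}(N)\gg N^{7/13}(\log N)^{-3/2}$. We also show that $2/3$ is the true exponent for sets in which no ratio of two frequencies is extremely close to $1$. For general sets the exact exponent remains open.
\end{abstract}

\maketitle

\section{Introduction}

In 1952, a study of Dirichlet series led Bohr \cite{Bohr} to ask how small a sum of $N$ sines can be. For a finite set $A\subseteq\NN^{>0}$, let
\[
\Sn(A)=\max_{x\in\RR}\Big|\sum_{a\in A}\sin(2\pi ax)\Big|,\quad\text{and}\quad
\Sn(N)=\inf_{\substack{A\subseteq\NN^{>0}\\|A|=N}}\Sn(A).
\]
The corresponding sum of cosines equals $N$ at the origin, and it is not obvious even that $\Sn(N)=o(N)$. This was proved by Bourgain \cite{Bourgain84}, whose random construction gives $\Sn(N)\ll N^{2/3}$. In the other direction, Parseval's identity gives $\Sn(N)\geq (N/2)^{1/2}$. Konyagin \cite{Konyagin97} improved this to
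\[
\Sn(N)\gg\Big(\frac{N\log N}{\log\log N}\Big)^{1/2},
\]
and we know of no better lower bound. See \cite{Kahane,Montgomery} for background. These results leave the exponent of $\Sn(N)$ anywhere between $1/2$ and $2/3$, and the first thing to decide is whether the trivial bound gives the right one.

\begin{question}\label{q:main}
Is it true that $\Sn(N)=N^{1/2+o(1)}$?
\end{question}

If the sines may carry signs, then the Rudin--Shapiro polynomials give sums of size $O(N^{1/2})$. A negative answer must therefore use the positivity of the coefficients. For Chowla's cosine problem, the best-known question of this type, the first power bounds were found recently by Bedert \cite{BedertChowla} and by Jin, Milojevi\'c, Tomon, and Zhang \cite{JMTZ}. We do not use their arguments.

Our first result answers Question~\ref{q:main} in the negative. It applies to all positive coefficients.

\begin{theorem}\label{thm:one}
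Let $N\geq2$. Then the following hold:\medskip

\noindent\emph{(i)} we have $\Sn(N)\gg N^{7/13}(\log N)^{-3/2}$.\medskip

\noindent\emph{(ii)} for every set $A$ of $N$ positive integers and all positive reals $(c_a)_{a\in A}$,
\[
\sum_{a\in A}c_a\ll N^{6/13}(\log N)^{3/2}\max_{x\in\RR}\Big|\sum_{a\in A}c_a\sin(2\pi ax)\Big|.
\]
\end{theorem}

Statement (i) is the case $c_a=1$ of statement (ii). The trivial exponent in (ii) is $1/2$, and by Bourgain's example no exponent below $1/3$ is possible.

We do not determine the exponent of $\Sn(N)$. Our second result determines it under a mild separation condition. Say that $A$ is \emph{$\delta$-separated} if $a'\geq(1+\delta)a$ whenever $a<a'$ are elements of $A$.

\begin{theorem}\label{thm:two}
Let $N\geq 2$ and $0<\delta\leq1$. If $A$ is a $\delta$-separated set of $N$ positive integers, then
\[
\Sn(A)\gg\frac{N^{2/3}}{(\log N)^{2/3}(\log(2/\delta))^{1/3}}.
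\]
\end{theorem}

Thus $\Sn(A)\geq N^{2/3-o(1)}$ as soon as $\delta\geq\exp(-N^{o(1)})$. Bourgain's construction produces sets with $\delta\gg N^{-2}$ (see Remark~\ref{rem:sharp}), so in this range the exponent $2/3$ is optimal.

The proof has some features in common with the work of Jing and Wu \cite[Sections 3 and 5]{JW} on $(k,\ell)$-sum-free sets, which builds on Bourgain \cite{Bourgain97} and on McGehee, Pigno, and Smith \cite{MPS}. There the frequencies are cut into consecutive blocks, and a test function is assembled one block at a time, with a compensating term that keeps its norm bounded. Unwanted terms are sifted out at a logarithmic cost, and a sine series is used together with a cosine series.

In our proof the roles of $L^1$ and $L^\infty$ are exchanged. Our test function is a compensated Riesz product. Unwanted terms are removed by the extraction of the linear term of such a product, an idea from the theory of Sidon sets due to Drury \cite{Drury} and M\'ela \cite{Mela}. The cosine version of the product controls the terms that are sifted out of the sine version. It then remains to show that the compensating terms are very rarely large. We deduce this from Chang's lemma \cite{Chang} and a structural result for bounded sine polynomials, Proposition~\ref{prop:structure}, which is the main new ingredient. Additive dimension plays a related role in Bedert's work on sum-free sets \cite{BedertSumfree}.

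\subsection*{Overview}
Section 2 collects some facts about progressions and about bounded sine polynomials. We construct the test function in Section 3. In Section 4, we prove the structural result and use it to bound the compensating terms. Both theorems are proved in Section 5, and Section 6 contains some open problems.

\section{Preliminaries}

\subsection{Notation}
We write $f\ll g$ or $f=O(g)$ if $|f|\leq Cg$ for an absolute constant $C$, and we let $[m]=\{1,\dots,m\}$. Let $\mu$ be the Haar probability measure on $\TT=\RR/\ZZ$, let $e(x)=e^{2\pi ix}$, and let $\wh f(m)=\int_\TT f(x)e(-mx)\,d\mu(x)$. The \emph{spectrum} of $f$ is the support of $\wh f$. A \emph{dyadic interval} is an interval $[2^s,2^{s+1})$ with $s\geq0$ an integer.

\subsection{Additive combinatorics}
Given a finite set $\Gamma\subseteq\ZZ$ and a positive integer $h$, let
\[
P(\Gamma,h)=\Big\{\sum_{\gamma\in\Gamma}m_\gamma\gamma\ \Big|\ m_\gamma\in\ZZ,\ |m_\gamma|\leq h\Big\}.
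\]
This set is symmetric and contains $0$, and $P(\Gamma,h)+P(\Gamma,h')=P(\Gamma,h+h')$.

The set $\Gamma$ is \emph{dissociated} if its subset sums are distinct. Rudin's inequality \cite{Rudin} (see also \cite[Section 4.5]{TV}) states that if $\Gamma$ is dissociated and $p\geq2$, then every function $f$ on $\TT$ with spectrum in $\Gamma$ satisfies $\|f\|_p\ll\sqrt p\,\|f\|_2$. We need the following standard consequence, due to Chang \cite{Chang}.

\begin{lemma}\label{lem:chang}
Let $H\geq1$ and $0<\theta\leq1$, and let $\Omega\subseteq\TT$ satisfy $\mu(\Omega)\geq e^{-H}$. Let $\Delta$ be a finite set of integers such that $|\int_\Omega e(dx)\,d\mu(x)|\geq\theta\mu(\Omega)$ for all $d\in\Delta$. Then there is $\Gamma\subseteq\Delta$ with $|\Gamma|\ll\theta^{-2}H$ and $\Delta\subseteq P(\Gamma,1)$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be a maximal dissociated subset of $\Delta$, so that $\Delta\subseteq P(\Gamma,1)$. Choose $f=\sum_{\gamma\in\Gamma}\varepsilon_\gamma e(\gamma x)$ with $|\varepsilon_\gamma|=1$ so that the average of $f$ on $\Omega$ is at least $\theta|\Gamma|$. The inequalities of H\"older and Rudin, with $p=2H$, give
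\[
\theta|\Gamma|\leq\mu(\Omega)^{-1/p}\|f\|_p\ll (H|\Gamma|)^{1/2}.\qedhere
\]
\end{proof}

The next lemma says that a progression of low rank occupies few scales, and that it behaves roughly like a subgroup.

\begin{lemma}\label{lem:prog}
Let $D,h$ be positive integers, and let $|\Gamma|\leq D$. Then the following hold:\medskip

\noindent\emph{(i)} the set $P(\Gamma,h)$ meets $O(D\log(2Dh))$ dyadic intervals.\medskip

\noindent\emph{(ii)} there is a probability measure $\nu$ on $\TT$ such that $\wh\nu$ is even and takes values in $[0,1]$, we have $\wh\nu\geq1/2$ on $P(\Gamma,h)$, and $\wh\nu$ vanishes outside $P(\Gamma,8Dh)$.
\end{lemma}

\begin{proof}
(i) Take one element of $P(\Gamma,h)$ from every second dyadic interval that it meets, and suppose that this gives $t\geq 1$ elements. Each is more than twice the previous one, so their subset sums are distinct. These sums lie in $P(\Gamma,th)$. Hence $2^t\leq(3th)^D$, that is,
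\[
t/D\leq\log_2(t/D)+\log_2(3Dh).
\]
It follows that $t\ll D\log(2Dh)$.

(ii) For every $k$, the set $P(\Gamma,2k)$ is covered by at most $2^{D}$ translates of $P(\Gamma,k)$. Let $k$ go from $2Dh$ to $4Dh$ in $2D$ steps of length $h$. At one of these steps we have $|P(\Gamma,k+h)|\leq\sqrt2\,|P(\Gamma,k)|$. For this $k$, let $P=P(\Gamma,k)$ and
\[
d\nu=\frac1{|P|}\Big|\sum_{m\in P}e(mx)\Big|^2d\mu,\quad\text{so that}\quad\wh\nu(m)=\frac{|P\cap(P+m)|}{|P|}.
\]
Then $\wh\nu$ vanishes outside $P-P\subseteq P(\Gamma,8Dh)$. If $m\in P(\Gamma,h)$, then both $P$ and $P+m$ lie in $P(\Gamma,k+h)$, so $\wh\nu(m)\geq2-\sqrt2>1/2$.
\end{proof}

\subsection{Bounded sine polynomials}
For the rest of the paper, fix a set $A$ of $N\geq2$ positive integers and positive reals $(c_a)_{a\in A}$. The \emph{weight} of a set $E\subseteq\RR$ is $c(E)=\sum_{a\in A\cap E}c_a$. We put
\[
K=\max_{x\in\TT}\Big|\sum_{a\in A}c_a\sin(2\pi ax)\Big|,\qquad n=c(A),\qquad L=\frac nK,
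\]
and
\[
F(x)=\sum_{a\in A}c_a\big(e(ax)-e(-ax)\big).
\]
Thus $\|F\|_\infty=2K$. Parseval's identity gives $\sum_a c_a^2\leq2K^2$, and so by the Cauchy--Schwarz inequality
\begin{equation}\label{eq:L}
1\leq L\leq\sqrt{2N}.
\end{equation}

The following lemma is essentially the easy half of Fefferman's description of the BMO functions with nonnegative coefficients; see \cite{SS}.

\begin{lemma}\label{lem:pairs}
For every positive integer $\ell$,
\[
\sum_{\substack{a,a'\in A\cap[2\ell,\infty)\\|a-a'|<\ell}}c_ac_{a'}\leq8K^2.
\]
Moreover, every dyadic interval has weight at most $4K$.
\end{lemma}

\begin{proof}
For $m\geq1$, the $m$-th Fourier coefficient of $F(x)\sum_{y=0}^{2\ell-1}e(-yx)$ is $c([m,m+2\ell))$. By Parseval's identity,
\[
\sum_{m\geq1}c([m,m+2\ell))^2\leq8K^2\ell.
\]
Each pair $a,a'$ in the statement lies in more than $\ell$ of these intervals, which proves the first assertion. In particular, $c([2\ell,3\ell))^2+c([3\ell,4\ell))^2\leq8K^2$, so $c([2\ell,4\ell))\leq4K$. Finally, $c([1,2))\leq2K$ since $\sum_ac_a^2\leq2K^2$.
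\end{proof}

We can therefore cut $A$ into widely spaced blocks of comparable weight.

\begin{lemma}\label{lem:blocks}
Let $g,\Lambda$ be positive integers such that $w:=n/(2\Lambda)\geq(8g+4)K$. Then there are sets $A_1,\dots,A_\Lambda\subseteq A$ and positive integers $\ell_1,\dots,\ell_\Lambda$ such that, for every $j$,
\[
w\leq c(A_j)\leq2w,\qquad \min A_j\geq2^g\ell_j,\qquad \ell_j>2^g\max A_{j-1},
\]
where the last condition is omitted for $j=1$.
\end{lemma}

\begin{proof}
We go through the dyadic intervals in increasing order. In round $j$, suppose that the first unused interval starts at $M$. We set $\ell_j=2^gM$ and skip $2g$ intervals. We then put the elements of the following intervals into $A_j$, one interval at a time, until $c(A_j)\geq w$. By Lemma~\ref{lem:pairs}, a round uses weight at most $8gK+w+4K\leq2w$. As $n=2\Lambda w$, we can complete $\Lambda$ rounds.
\end{proof}

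\section{A compensated Riesz product}

Let $A_j$ and $\ell_j$ be as in Lemma~\ref{lem:blocks}. Given subsets $B_j\subseteq A_j$, we define
\begin{equation}\label{eq:XY}
X_j(x)=\sum_{b\in B_j}c_be(bx),\qquad
Y_j(x)=\sum_{\substack{b,b'\in B_j\\|b-b'|<\ell_j}}c_bc_{b'}e((b-b')x).
\end{equation}
The real-valued function $Y_j$ is the low-frequency part of $|X_j|^2$. It will be the compensating term for the $j$-th block.

\begin{proposition}\label{prop:test}
Let $I\subseteq[\Lambda]$ and $T\geq K^2/N$. Suppose that
\begin{equation}\label{eq:rare}
\mu\{x\in\TT\mid Y_j(x)>T\text{ for some }j\in I\}\leq N^{-4\Lambda}.
\end{equation}
Then
\[
\sum_{j\in I}\sum_{b\in B_j}c_b^2\ll K\sqrt T\log N.
\]
\end{proposition}

\begin{proof}
Let $\rho=T^{-1/2}$. For a complex number $\zeta$ with $|\zeta|\leq\rho$, define
\begin{align}
W_{j,\zeta}&=1+\tfrac12\Big(\zeta X_j+\overline{\zeta}\,\overline{X_j}+|\zeta|^2\big(|X_j|^2-Y_j\big)\Big)\label{eq:W1}\\
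&=\tfrac12\,|1+\zeta X_j|^2+\tfrac12\big(1-|\zeta|^2Y_j\big).\label{eq:W2}
\end{align}
Our test function is $\Phi_\zeta=\prod_{j\in I}W_{j,\zeta}$. We first show that
\begin{equation}\label{eq:L1}
\|\Phi_\zeta\|_1\leq3\quad\text{whenever }|\zeta|\leq\rho.
\end{equation}

By \eqref{eq:W1}, every $m$ in the spectrum of $W_{j,\zeta}-1$ satisfies $\ell_j\leq|m|\leq\max A_j$. By Lemma~\ref{lem:blocks}, we have $\sum_{j'<j}\max A_{j'}<\ell_j$. So multiplying the product of the earlier factors by $W_{j,\zeta}$ does not change its integral, and hence $\int_\TT\Phi_\zeta\,d\mu=1$.

By \eqref{eq:W2}, the function $\Phi_\zeta$ is real, and it is nonnegative outside the set in \eqref{eq:rare}. By \eqref{eq:L} we have $\rho n\leq\sqrt2N$, so \eqref{eq:W1} gives $|W_{j,\zeta}|\leq(1+\rho n)^2\leq N^4$. Thus $|\Phi_\zeta|\leq N^{4\Lambda}$ everywhere, and the negative part of $\Phi_\zeta$ has integral at most $1$. This proves \eqref{eq:L1}.

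Now let $t$ be a real variable, and consider the polynomial
\[
p(t)=\int_\TT F\,\Phi_{i\rho t}\,d\mu.
\]
By \eqref{eq:L1}, we have $|p(t)|\leq6K$ for $|t|\leq1$. The linear term of $p$ is the quantity that we want to bound:
\[
p'(0)=\frac{i\rho}2\sum_{j\in I}\int_\TT F\,(X_j-\overline{X_j})\,d\mu=-i\rho\sum_{j\in I}\sum_{b\in B_j}c_b^2.
\]

To control the other terms, we compare $\Phi_{i\rho t}$ with $\Phi_{\rho t}$. The functions $X_j$, $\overline{X_j}$, and $|X_j|^2-Y_j$ have nonnegative Fourier coefficients. Therefore, for every $m$, the polynomial $t\mapsto\wh{\Phi_{\rho t}}(m)$ has nonnegative coefficients, and these dominate the absolute values of the corresponding coefficients of $t\mapsto\wh{\Phi_{i\rho t}}(m)$. Their sum is $\wh{\Phi_\rho}(m)$, which is at most $3$ by \eqref{eq:L1}. Since $\sum_m|\wh F(m)|=2n$, the absolute values of the coefficients of $p$ sum to at most $6n$.

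Let $u=\lceil\log_2L\rceil+1$, and let $q$ be the sum of the terms of $p$ of degree at most $u$. For $|t|\leq1/2$ we have
\[
|q(t)|\leq 6K+6n\cdot2^{-u}\leq12K.
\]
Bernstein's inequality states that a polynomial of degree at most $u$ that is bounded by $M$ on $[-1,1]$ has derivative at most $uM$ in absolute value at $0$. Applying it to $q(t/2)$, we get $|p'(0)|=|q'(0)|\leq24uK$. As $u\ll\log N$ by \eqref{eq:L}, the proposition follows.
\end{proof}

\section{Structure of bounded sine polynomials}

Lemma~\ref{lem:pairs} gives $\|Y_j\|_\infty\leq8K^2$. With $T=8K^2$, Proposition~\ref{prop:test} says no more than Parseval's identity. In this section we show that most of the functions $Y_j$ are smaller than $K^2$ by a power of $L$, outside a set of very small measure.

Throughout the section, we assume that $N$ is sufficiently large and that $L\geq N^{1/3}$. Let
\[
Q=\lceil\log_2(2N)\rceil,\qquad g=\lceil(Q+1)\log_2(16N)\rceil,\qquad\Lambda=\lfloor L^{1/3}\rfloor.
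\]
Then $w=n/(2\Lambda)\geq KL^{2/3}/2\geq(8g+4)K$, so Lemma~\ref{lem:blocks} provides sets $A_j$ and integers $\ell_j$. We discard the elements that have heavy neighborhoods by setting
\[
\kappa=\frac{16K^2}{w}=\frac{32\Lambda K}{L},\qquad
B_j=\big\{b\in A_j\ \big|\ c\big(A_j\cap(b-\ell_j,b+\ell_j)\big)\leq\kappa\big\}.
\]
By Lemma~\ref{lem:pairs}, we have $\kappa\, c(A_j\setminus B_j)\leq8K^2$. Hence
\begin{equation}\label{eq:Bj}
c(B_j)\geq w/2.
\end{equation}
Define $Y_j$ by \eqref{eq:XY}. For $\Delta\subseteq\ZZ$, let
\[
r_j(\Delta)=\sum_{d\in\Delta}\wh{Y_j}(d)=\sum_{\substack{b,b'\in B_j,\ |b-b'|<\ell_j\\ b-b'\in\Delta}}c_bc_{b'}.
\]
Lemma~\ref{lem:pairs} gives $r_j(\ZZ)\leq8K^2$. The next proposition shows that, for a typical $j$, only a small part of this bound can be attained on a progression of low rank.

\begin{proposition}\label{prop:structure}
Let $D$ be a positive integer. For each $j\in[\Lambda]$, let $\Gamma_j$ be a set of at most $D$ integers in $(-\ell_j,\ell_j)$. Then
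\[
\frac1\Lambda\sum_{j=1}^\Lambda r_j\big(P(\Gamma_j,1)\big)\ll K^2(\log N)^3\Big(\frac1\Lambda+\sqrt{\frac DL}\,\Big).
\]
\end{proposition}

The idea is to apply Bessel's inequality to $F$ modulo a progression generated by several of the sets $\Gamma_j$. Positive frequencies in the same class then add up, but they may be cancelled by negative frequencies in that class. We will see that a negative frequency can do this only if it lies at one of the few scales occupied by the progression. Choosing the sets $\Gamma_j$ at random makes this effect smaller still.

\begin{proof}
We may assume that $D\leq L$, since $r_j(\ZZ)\leq8K^2$. Let
\[
k=\min\big\{\lfloor\Lambda/2\rfloor,\lfloor\sqrt{L/D}\rfloor\big\},\qquad h_s=(16kD)^s\quad(0\leq s\leq Q),\qquad h=h_Q.
\]
Then $k\geq1$ and $kD\leq L\leq N$. Hence $4hD\leq(16N)^{Q+1}\leq2^g$, and so
\begin{equation}\label{eq:small}
|z|\leq hD\ell_j\leq b/4\qquad\text{for all }z\in P(\Gamma_j,h)\text{ and }b\in B_j.
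\end{equation}

For $I\subseteq[\Lambda]$, write $P_I(m)=P\big(\bigcup_{j\in I}\Gamma_j,m\big)$, and let
\[
E_I=\big\{a\in A\ \big|\ P_I(2h)\cap[a/2,3a]\neq\varnothing\big\}.
\]
Suppose that $|I|\leq k$. Since $\log h\ll(\log N)^2$, Lemma~\ref{lem:prog}~(i) shows that $E_I$ is covered by $O(kD(\log N)^2)$ dyadic intervals. By Lemma~\ref{lem:pairs},
\begin{equation}\label{eq:EI}
c(E_I)\ll kDK(\log N)^2.
\end{equation}
For $j\notin I$, define
\begin{align*}
U(I,j)&=B_j\cap E_I,\\
V(I,j)&=\big\{a\in A\ \big|\ a+b\in P_{I\cup\{j\}}(h)\text{ for some }b\in B_j\setminus E_I\big\}.
\end{align*}

\begin{claim}\label{cm:1}
For each fixed $I$, the sets $V(I,j)$ with $j\notin I$ are pairwise disjoint subsets of $E_I$.
\end{claim}

\noindent\emph{Proof of Claim \ref{cm:1}.}
Let $a\in V(I,j)$, and let $b\in B_j\setminus E_I$ be as in the definition. By \eqref{eq:small}, there is $p\in P_I(h)$ such that
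\[
p-a\in[3b/4,\,5b/4].
\]
If $a\leq b$, then $p\in[b/2,3b]$, which contradicts $b\notin E_I$. So $a>b$. Then $p\in[a,3a]$, and hence $a\in E_I$.

Suppose that we also have $a\in V(I,j')$ for some $j'<j$, and let $b'$ and $p'$ be the corresponding elements. By Lemma~\ref{lem:blocks}, we have $b'\leq4^{-g}b\leq b/5$, so $p'-a\in[0,b/4]$. Therefore $p-p'$ is an element of $P_I(2h)$ lying in $[b/2,5b/4]$. This again contradicts $b\notin E_I$, and the claim follows.\medskip

For a set $I\subseteq[\Lambda]$ of size $k$, let
\[
Z(I)=\sum_{j\in I}\Big(c\big(U(I\setminus\{j\},j)\big)+c\big(V(I\setminus\{j\},j)\big)\Big).
\]
Choose $I$ uniformly at random among the sets of size $k$, and then choose $j\in I$ uniformly. Given $I'=I\setminus\{j\}$, the index $j$ is uniformly distributed on the complement of $I'$, which has more than $\Lambda/2$ elements. The sets $U(I',j)$ are disjoint subsets of $E_{I'}$, and by Claim~\ref{cm:1} so are the sets $V(I',j)$. Hence \eqref{eq:EI} gives
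\begin{equation}\label{eq:EZ}
\mathbb E\,Z(I)\ll\frac{k^2DK(\log N)^2}{\Lambda}.
\end{equation}

\begin{claim}\label{cm:2}
For every $I\subseteq[\Lambda]$ of size $k$, we have
\[
\sum_{j\in I}r_j\big(P(\Gamma_j,1)\big)\ll K^2(\log N)^2+\kappa Z(I)\log N.
\]
\end{claim}

\noindent\emph{Proof of Claim \ref{cm:2}.}
Write $Z=Z(I)$, and let
\[
B=\bigcup_{j\in I}B_j,\qquad U=\bigcup_{j\in I}U(I\setminus\{j\},j),\qquad V=\bigcup_{j\in I}V(I\setminus\{j\},j).
\]
Then $c(U)\leq Z$ and $c(V)\leq Z$. By the definition of $V$,
\begin{equation}\label{eq:V}
\text{if }a\in A,\ b\in B\setminus U,\text{ and }a+b\in P_I(h),\text{ then }a\in V.
\end{equation}

For $b\in B$ and $0\leq s\leq Q$, let $\deg_s(b)=c\big(b+P_I(h_s)\big)$. For $\sigma>0$, let $B(\sigma)=\{b\in B\mid\deg_0(b)\geq\sigma\}$. By the definition of $B_j$,
\begin{equation}\label{eq:layer}
\sum_{j\in I}r_j\big(P(\Gamma_j,1)\big)\leq\sum_{b\in B}c_b\min\{\kappa,\deg_0(b)\}=\int_0^\kappa c(B(\sigma))\,d\sigma.
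\end{equation}
We will show that
\begin{equation}\label{eq:Bsigma}
c(B(\sigma))\ll\Big(\frac{K^2}\sigma+Z\Big)\log N\qquad\text{whenever }\sigma\geq K^2/n.
\end{equation}
This implies the claim. Indeed, the range $\sigma<K^2/n$ contributes at most $K^2$ to \eqref{eq:layer}, and $\kappa=32\Lambda K^2/n$ with $\log(32\Lambda)\ll\log N$.

Fix $\sigma\geq K^2/n$. For $b\in B(\sigma)$, the numbers $\deg_0(b)\leq\dots\leq\deg_Q(b)$ lie in $[\sigma,n]$, and $n/\sigma\leq L^2\leq2^Q$ by \eqref{eq:L}. Hence there is $s<Q$ such that
\begin{equation}\label{eq:stable}
\deg_{s+1}(b)\leq2\deg_s(b).
\end{equation}
For each $s<Q$, let $B^{(s)}$ be the set of $b\in B(\sigma)\setminus U$ that satisfy \eqref{eq:stable}. To prove \eqref{eq:Bsigma}, it suffices to show that $c(B^{(s)})\ll K^2/\sigma+Z$.

Let $R$ be a maximal subset of $B^{(s)}$ in which no two distinct elements differ by an element of $P_I(h_{s+1})$, and let $M=\sum_{b\in R}\deg_s(b)$. By maximality, $B^{(s)}\subseteq R+P_I(h_{s+1})$. So \eqref{eq:stable} and the definition of $B(\sigma)$ give
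\begin{equation}\label{eq:M}
c(B^{(s)})\leq2M,\qquad |R|\leq M/\sigma.
\end{equation}

Apply Lemma~\ref{lem:prog}~(ii) to $\bigcup_{j\in I}\Gamma_j$, with $kD$ and $h_s$ in place of $D$ and $h$. We obtain a probability measure $\nu$ such that $\wh\nu\geq1/2$ on $P_I(h_s)$ and $\wh\nu=0$ outside $P_I(h_{s+1}/2)$. For $b\in R$, let
\[
V_b=\{a\in A\mid a+b\in P_I(h_{s+1}/2)\}.
\]
Since $0\leq\wh\nu\leq1$, we have
\begin{equation}\label{eq:coeff}
\int_\TT F(x)e(-bx)\,d\nu(x)=\sum_{a\in A}c_a\big(\wh\nu(b-a)-\wh\nu(b+a)\big)\geq\frac{\deg_s(b)}2-c(V_b).
\end{equation}
The sets $V_b$ are pairwise disjoint by the choice of $R$, and they are contained in $V$ by \eqref{eq:V}. Thus $\sum_{b\in R}c(V_b)\leq Z$.

The choice of $R$ also shows that the functions $e(bx)$, $b\in R$, are orthonormal in $L^2(\nu)$. We sum \eqref{eq:coeff} over $b\in R$ and use the inequalities of Cauchy--Schwarz and Bessel. Together with \eqref{eq:M}, this gives
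\[
\frac M2-Z\leq|R|^{1/2}\|F\|_{L^2(\nu)}\leq2K\sqrt{M/\sigma}.
\]
Hence $M\leq\max\{4Z,64K^2/\sigma\}$. By \eqref{eq:M}, this proves \eqref{eq:Bsigma}, and with it the claim.\medskip

Finally, we average Claim~\ref{cm:2} over $I$. Using \eqref{eq:EZ} and $\kappa=32\Lambda K/L$, we obtain
\[
\frac k\Lambda\sum_{j=1}^\Lambda r_j\big(P(\Gamma_j,1)\big)\ll K^2(\log N)^2+\frac{k^2DK^2(\log N)^3}{L}.
\]
Now divide by $k$. The proposition follows, since $1/k\ll1/\Lambda+\sqrt{D/L}$ and $kD/L\leq\sqrt{D/L}$.
\end{proof}

Chang's lemma turns this into a bound for the averages of $Y_j$ over small sets.

\begin{corollary}\label{cor:tail}
Let $H\geq1$, and let $\Omega_1,\dots,\Omega_\Lambda\subseteq\TT$ be sets of measure at least $e^{-H}$. Then
\[
\frac1\Lambda\sum_{j=1}^\Lambda\frac1{\mu(\Omega_j)}\Big|\int_{\Omega_j}Y_j\,d\mu\Big|\ll K^2(\log N)^4\Big(\frac1\Lambda+\sqrt{\frac HL}\,\Big).
\]
\end{corollary}

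\begin{proof}
For $0<\theta\leq1$, let $\Delta_j(\theta)$ be the set of integers $d\in(-\ell_j,\ell_j)$ such that $|\int_{\Omega_j}e(dx)\,d\mu(x)|\geq\theta\mu(\Omega_j)$. Since $\wh{Y_j}\geq0$, we have
\[
\frac1{\mu(\Omega_j)}\Big|\int_{\Omega_j}Y_j\,d\mu\Big|\leq\int_0^1r_j(\Delta_j(\theta))\,d\theta.
\]
The range $\theta<1/L$ contributes at most $8K^2/L\leq8K^2/\Lambda$. For each $\theta\geq1/L$, Lemma~\ref{lem:chang} gives sets $\Gamma_j\subseteq\Delta_j(\theta)$ of size $O(\theta^{-2}H)$ with $\Delta_j(\theta)\subseteq P(\Gamma_j,1)$. By Proposition~\ref{prop:structure},
\[
\frac1\Lambda\sum_{j=1}^\Lambda r_j(\Delta_j(\theta))\ll K^2(\log N)^3\Big(\frac1\Lambda+\frac1\theta\sqrt{\frac HL}\,\Big).
\]
Integrating over $1/L\leq\theta\leq1$ completes the proof.
\end{proof}

\section{Lower bounds}

\subsection{Proof of Theorem~\ref{thm:one}}
We must show that $L\ll N^{6/13}(\log N)^{3/2}$. By \eqref{eq:L}, we may assume that $N$ is large and that $L\geq N^{1/3}$. We use the notation of Section 4. Let
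\[
H=5\Lambda\log N,\qquad T=CK^2(\log N)^4\Big(\frac1\Lambda+\sqrt{\frac HL}\,\Big),
\]
where $C\geq1$ is a large absolute constant. Let $I$ be the set of $j\in[\Lambda]$ such that
\[
\mu\{x\in\TT\mid Y_j(x)>T\}<e^{-H}.
\]
We apply Corollary~\ref{cor:tail} with $\Omega_j=\{x\mid Y_j(x)>T\}$ for $j\notin I$, and with $\Omega_j=\TT$ for $j\in I$. It gives $(\Lambda-|I|)T\ll\Lambda T/C$. Hence $|I|\geq\Lambda/2$ if $C$ is large enough.

We have $T\geq K^2/N$, and \eqref{eq:rare} holds because $\Lambda e^{-H}=\Lambda N^{-5\Lambda}\leq N^{-4\Lambda}$. By \eqref{eq:Bj}, the sets $B_j$ with $j\in I$ have total weight at least $\Lambda w/4=n/8$. The Cauchy--Schwarz inequality and Proposition~\ref{prop:test} now give
\[
\frac{n^2}{64N}\leq\sum_{j\in I}\sum_{b\in B_j}c_b^2\ll K\sqrt T\log N.
\]
Since $\Lambda=\lfloor L^{1/3}\rfloor$, we have $T\ll K^2L^{-1/3}(\log N)^{9/2}$. Dividing by $K^2$, we conclude that
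\[
L^{13/6}\ll N(\log N)^{13/4}.
\]
This proves (ii). Taking $c_a=1$ for all $a$ gives (i).\qed

\begin{remark}
Theorem~\ref{thm:one} also holds for distinct positive real frequencies $\lambda_1,\dots,\lambda_N$, with the supremum taken over $\RR$. Given $\varepsilon>0$, Dirichlet's theorem provides arbitrarily large $q$ such that each $q\lambda_j$ is within $\varepsilon$ of an integer $a_j$. For large $q$ these integers are positive and distinct, and $|\sin(2\pi a_jx)-\sin(2\pi\lambda_jqx)|\leq2\pi\varepsilon$ on $[0,1]$. It remains to let $\varepsilon\to0$.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:two}}
Here $c_a=1$ for all $a$, so $n=N$ and $K=\Sn(A)$. Let
\[
g=\lceil\log_2(2/\delta)\rceil,\qquad\Lambda=\Big\lfloor\frac{N}{(16g+8)K}\Big\rfloor.
\]
If $\Lambda=0$, then $K\gg N/g$. Together with $K^2\geq N/2$, this gives $K^3\gg N^2/g$, which is enough.

Suppose that $\Lambda\geq1$. Then $w=N/(2\Lambda)$ satisfies $(8g+4)K\leq w\ll gK$. Apply Lemma~\ref{lem:blocks}, and take $B_j=A_j$. Distinct elements of $A_j$ differ by at least $\delta2^g\ell_j\geq\ell_j$. Hence $Y_j$ is the constant $|A_j|$, which is at most $2w$.

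We may therefore apply Proposition~\ref{prop:test} with $I=[\Lambda]$ and $T=2w\geq K\geq K^2/N$, since the set in \eqref{eq:rare} is empty. We obtain
\[
\frac N2\leq\sum_{j=1}^\Lambda|A_j|\ll K\sqrt{gK}\log N.
\]
Thus $K\gg N^{2/3}g^{-1/3}(\log N)^{-2/3}$, as required.\qed

\begin{remark}\label{rem:sharp}
We recall Bourgain's random construction \cite{Bourgain84,Kahane} in order to check that it gives separated sets. Let $R$ be large. Put each integer $a$ with $R\leq a\leq Re^{\sqrt R}$ into $A$ independently with probability $R/a$. With high probability, $N=|A|$ has order $R^{3/2}$.

The expectation of the sine sum is $O(R)$ at every point, because the partial sums of $\sum_a\sin(2\pi ax)/a$ are uniformly bounded. The variance is $O(R^{3/2})$. By Chernoff's bound and a union bound over $e^{O(\sqrt R)}$ equally spaced points, $\Sn(A)\ll R\ll N^{2/3}$ with high probability.

Finally, the expected number of pairs in $A$ with $a<a'<(1+\delta)a$ is $O(\delta R^{5/2})$. So with high probability $A$ is $R^{-3}$-separated, and $R^{-3}\gg N^{-2}$. For these sets Theorem~\ref{thm:two} is sharp up to a factor $O(\log N)$.
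\end{remark}

\section{Concluding remarks}

We have shown that
\[
N^{7/13}(\log N)^{-3/2}\ll\Sn(N),
\]
while Bourgain's upper bound is $N^{2/3}$. We see no reason for $7/13$ to be the truth. By Theorem~\ref{thm:two}, a construction that beats Bourgain's by a power of $N$ would have to contain extremely close pairs of frequencies, and we expect that such pairs do not help.

\begin{conjecture}\label{conj:sharp}
We have $\Sn(N)=N^{2/3+o(1)}$.
\end{conjecture}

Our argument falls short of Conjecture~\ref{conj:sharp} in two places. First, the threshold $T$ comes from the bound of Corollary~\ref{cor:tail}, which is much larger than the mean of $Y_j$. Second, the term $\sqrt{H/L}$ in that corollary restricts us to about $L^{1/3}$ blocks, whereas the proof of Theorem~\ref{thm:two} uses nearly $L$ blocks.

One can also ask for the analogue of Theorem~\ref{thm:one} (ii) with coefficients of both signs. The left side there is the uniform norm of the conjugate polynomial, so the following question is natural. The Cauchy--Schwarz inequality gives the bound $O(N^{1/2})$, and our proof does not improve on it, since we use positivity both in Proposition~\ref{prop:test} and in Proposition~\ref{prop:structure}.

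\begin{question}
Is there $\varepsilon>0$ such that
\[
\Big\|\sum_{a\in A}c_a\cos(2\pi ax)\Big\|_\infty\ll N^{1/2-\varepsilon}\Big\|\sum_{a\in A}c_a\sin(2\pi ax)\Big\|_\infty
\]
for every set $A$ of $N$ positive integers and all real coefficients $c_a$?
\end{question}

\end{document}
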